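\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\newcommand{\lam}{\lambda}
\newcommand{\pl}{\partial}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\hh}{\mathbb{H}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spin}{Spin}

\begin{document}

\title[Divisor of Selberg zeta functions and eta invariants]
{Divisor of Selberg zeta functions and eta invariants for homogeneous bundles
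over convex co-compact hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the divisor of the Selberg zeta function of an arbitrary
homogeneous vector bundle, with an arbitrary finite-dimensional twist, over a
convex co-compact hyperbolic manifold of dimension at least $3$. The order at a
point is the multiplicity of a resonance plus, at certain integral points, an
explicit alternating sum of twisted Betti numbers. On the way we prove
Patterson's conjecture, in the form given to it by Bunke and Olbrich but with
distribution coefficients, for convex co-compact subgroups of all rank one
groups. We deduce Millson's formula for every locally homogeneous Dirac
operator, including the odd signature operator, with no condition on the
exponent of the group. In dimension $3$ the eta invariant is then shown to give
the argument of Zograf's function on the whole Schottky space.
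\end{abstract}
\maketitle

\section{Introduction}

The eta invariant of Atiyah, Patodi and Singer \cite{APS} is defined from the
spectrum of an operator, but on a closed hyperbolic manifold it can be read off
from the closed geodesics. Millson \cite{Mi} proved that the odd signature
operator $A$ satisfies $e^{\pi i\eta(A)}=Z^o(0)$, where $Z^o$ is a quotient of
two Selberg zeta functions. Moscovici and Stanton \cite{MS} extended this to
locally homogeneous Dirac operators on compact locally symmetric spaces.

Guillarmou, Moroianu and Park \cite{GMP} took up these questions on convex
co-compact manifolds $X_\Gamma=\Gamma\backslash\hh^{d+1}$ with $d=2n$. For the
spinor bundle they found the divisor of $Z^o$ and proved Millson's formula. For
the signature operator they obtained the formula, and an application to
Schottky space, under the condition $\delta_\Gamma<0$. Here $\delta_\Gamma+d/2$
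is the dimension of the limit set $\Lambda$. In this paper we remove that
condition, and we treat all homogeneous bundles.

Let $\sigma$ be an irreducible representation of $\Spin(d)$ and $\chi$ a
finite-dimensional representation of $\Gamma$. For large $\Re(\lam)$ set
\begin{equation}\label{defZ}
Z_\Gamma(\sigma,\chi,\lam):=\exp\Big(-\sum_{[\gamma]\neq1}
\frac{\tr\chi(\gamma)\,\tr\sigma(m_\gamma)}{j(\gamma)D(\gamma)}\,
e^{-\lam\ell(\gamma)}\Big).
\end{equation}
The sum is over conjugacy classes. The corresponding closed geodesic has length
$\ell(\gamma)$, multiplicity $j(\gamma)$, holonomy $m_\gamma$ and Poincar\'e map
$P(\gamma)$, and $D(\gamma)=|\det({\rm Id}-P(\gamma))|^{1/2}$. Meromorphic
continuation is known from the work of Fried \cite{Fr}, see also \cite{PP}, and
the divisor is understood for co-compact groups \cite{BO1,Ju}. In infinite
volume it was described for trivial $\sigma$ and $\chi$ by Patterson--Perry
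\cite{PP} and Bunke--Olbrich \cite{BO2}; twisted zeta functions of surfaces are
treated by Doll--Pohl \cite{DP}. For general $\sigma$, Bunke and Olbrich
developed the scattering theory and elements of a trace formula
\cite{BO3,BO4}. Olbrich \cite{Ol} computed the cohomology groups, with
hyperfunction coefficients, which were expected to govern the divisor, and left
their relation with the zeta function as a conjecture.

To state the result, let $\cW^\Lambda_k(\sigma,\lam_0)$ be the space of polar
parts at $\lam_0$, of order at most $k\leq\infty$, of meromorphic families of
distributions in the principal series of $\sigma$ which are supported in
$\Lambda$ (see Section \ref{s:prel}). The \emph{multiplicity of $\lam_0$ as a
resonance} is
\[m(\sigma,\chi,\lam_0):=\dim
H^0\big(\Gamma,\cW^\Lambda_\infty(\sigma,\lam_0)\otimes\chi\big).\]
Let $\mu=(\mu_1,\dots,\mu_r)$, $r=[d/2]$, be the highest weight of $\sigma$
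plus the half sum of the positive roots of $\Spin(d)$. Let $L(\sigma)$ be the
list of $d$ numbers formed by $\pm\mu_1,\dots,\pm\mu_r$ and, if $d$ is odd,
by $0$. We call $\lam_0$ \emph{special} for $\sigma$ if $\lam_0\in\mu_1+\zz$
and $\lam_0\notin L(\sigma)$. In that case $p=p(\sigma,\lam_0)$ denotes the
number of terms of $L(\sigma)$ larger than $\lam_0$, and $F=F(\sigma,\lam_0)$
the irreducible finite-dimensional representation of $\Spin(d+1,1)$ with
infinitesimal character $(-\lam_0,\mu)$. Finally, $w\sigma$ is the conjugate of
$\sigma$ by the nontrivial element of the restricted Weyl group.

\begin{theorem}\label{th1}
Let $\Gamma\subset\Spin(d+1,1)$, $d\geq2$, be torsion-free and convex
co-compact. For all $\sigma$, $\chi$ and $\lam_0\in\cc$, the number
$m(\sigma,\chi,\lam_0)$ is finite and
\[\ord_{\lam_0}Z_\Gamma(\sigma,\chi,\cdot)=m(\sigma,\chi,\lam_0)+
\begin{cases}
\displaystyle\sum_{j\geq1}(-1)^j\dim H^{d+1-p+j}(\Gamma,F\otimes\chi)
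&\text{if $\lam_0$ is special,}\\
0&\text{otherwise.}
\end{cases}\]
If $\chi$ is unitary, the zeta function of odd type
$Z_\Gamma(\sigma,\chi,\cdot)/Z_\Gamma(w\sigma,\chi,\cdot)$ has no zero or pole
in $\rr\cup\{\Re(\lam)>0\}$, and its order at any other point $\lam_0$ is
$m(\sigma,\chi,\lam_0)-m(w\sigma,\chi,\lam_0)$.
\end{theorem}

Zeros have positive order. For unitary $\chi$ and infinite volume, the non-real
resonances in the left half-plane are the scattering poles, with the same
multiplicities (Proposition \ref{scatt}). For spinors, Theorem \ref{th1} thus
gives separately the divisors of the two functions whose quotient is studied in
\cite{GMP}.

The first step of the proof works on every rank one symmetric space. The
definitions above extend to that setting, with $\sigma$ a representation of the
group $M$ of Section \ref{s:prel}.

\begin{theorem}\label{th2}
Let $G$ be a connected simple Lie group of real rank one with finite centre, and
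$\Gamma\subset G$ a torsion-free convex co-compact subgroup. For all $\sigma$,
$\chi$, $\lam_0$ and $1\leq k\leq\infty$, the numbers
$h^q_k:=\dim H^q(\Gamma,\cW^\Lambda_k(\sigma,\lam_0)\otimes\chi)$ are finite,
and
\[\ord_{\lam_0}Z_\Gamma(\sigma,\chi,\cdot)=\sum_q(-1)^qh^q_\infty.\]
For finite $k$ one has $\sum_q(-1)^qh_k^q=0$, and for all large finite $k$ the
order is also equal to $-\sum_q(-1)^q\,q\,h^q_k$.
\end{theorem}

This is Patterson's conjecture, with the passage from $k=1$ to large $k$
introduced in \cite{BO2}. In infinite volume it was proved there for real
hyperbolic manifolds, trivial $\sigma$ and $\chi$, and hyperfunction
coefficients. To our knowledge the general case is new.

We use the de Rham complex along the weak unstable foliation, an idea which goes
back to Guillemin, Patterson and Juhl \cite{Ju}. The results of
Dyatlov--Guillarmou \cite{DG} allow us to retract it onto a finite-dimensional
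complex of Pollicott--Ruelle resonant states, as Dang--Rivi\`ere \cite{DR} did
for the ordinary de Rham complex. To compute the higher cohomology we combine
horocyclic raising operators, as in \cite{DFG}, with intertwining operators and
wall crossing. The answer agrees with the one found for hyperfunctions in
\cite{Ol}, where translation functors are also used.
\vspace{0.3cm}

We now turn to eta invariants. A locally homogeneous Dirac operator $D$, twisted
by a unitary representation $\chi$, has a zeta function of odd type $Z^o_D$,
defined in \eqref{defZD}.

\begin{theorem}\label{th3}
Let $D$ be such an operator on a convex co-compact manifold
$\Gamma\backslash\hh^{2n+1}$. The local trace of $De^{-tD^2}$ is integrable,
and its integral $\Tr(De^{-tD^2})$ is $O(t^{-3/2})$ as $t\to\infty$. Moreover
\[\eta(D):=\frac1{\sqrt\pi}\int_0^\infty t^{-\frac12}\Tr(De^{-tD^2})\,dt
=\frac1{\pi i}\log Z^o_D(0),\]
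where the integral converges absolutely and the logarithm is continued along the
real axis from the value $0$ at $+\infty$. In particular
$e^{\pi i\eta(A)}=Z^o_A(0)$ for the odd signature operator, whatever the value
of $\delta_\Gamma$.
\end{theorem}

Regularized heat traces on the same manifolds have recently been used by Lee
\cite{Le} to study analytic torsion. Here no regularization is needed.
\vspace{0.3cm}

Our last result concerns the Schottky space $\mf{S}_g$, $g\geq2$. Zograf's
factorization formula, recalled in Section \ref{s:schottky}, involves the
determinant of the Laplacian of the boundary surface, its period matrix $\tau$,
the Liouville action $S$, and a holomorphic function $\Phi$ on $\mf{S}_g$.

\begin{theorem}\label{th4}
On all of $\mf{S}_g$ one has $\Phi=|\Phi|\,e^{-\pi i\eta(A)/2}$. The function
$\eta(A)$ is pluriharmonic on $\mf{S}_g$, and
\[\frac{{\rm Det}\,\Delta}{\det{\rm Im}\,\tau}\,
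\exp\Big(\frac{S}{12\pi}-i\pi\eta(A)\Big)\]
is holomorphic on $\mf{S}_g$.
\end{theorem}

This was proved in \cite{GMP} on the subset $\{\delta_\Gamma<0\}$, and the
extension was proposed there as a problem. We do not consider manifolds with
cusps, and we compute the higher cohomology only for real hyperbolic manifolds.

\section{Principal series and invariant distributions}\label{s:prel}

\subsection{Rank one groups}
Let $G=KAN$ be as in Theorem \ref{th2}, with Cartan decomposition
$\mf g=\mf k\oplus\mf p$. Let $M$ be the centralizer of $A$ in $K$, and put
$P=MAN$, $X=G/K$ and $\pl X=G/P$. We fix the positive unit vector $H\in\mf a$
and write $a_t=\exp(tH)$ and $\rho=\frac12\tr({\rm ad}\,H|_{\mf n})$. Elements
of $\mf g$ act on distributions on $G$ by right differentiation.

The group $\Gamma$ is discrete, nontrivial, torsion-free and convex co-compact.
It may be co-compact. We put $\Omega=\pl X\setminus\Lambda$. Each
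$\gamma\neq1$ in $\Gamma$ is conjugate in $G$ to $m_\gamma a_{\ell(\gamma)}$
with $m_\gamma\in M$ and $\ell(\gamma)>0$, and
\begin{equation}\label{Dgamma}
D(\gamma)=e^{\rho\ell(\gamma)}\det\big({\rm Id}
-\Ad(m_\gamma a_{\ell(\gamma)})|_{\bar{\mf n}}\big).
\end{equation}
Both $|\tr\chi(\gamma)|$ and the number of closed geodesics grow at most
exponentially with the length. So \eqref{defZ} converges in a half-plane which
does not depend on $\sigma$.

\subsection{Principal series}
Let $\sigma_\lam$ be the representation
$ma_tn\mapsto e^{(\rho-\lam)t}\sigma(m)$ of $P$. The principal series
$V(\sigma,\lam)$ is the space of distribution sections of
$G\times_P\sigma_\lam$ over $\pl X$. Restriction to $K$ identifies it with a
space independent of $\lam$.

Let $\mc P_k\subset\cc((z))/\cc[[z]]$ be the span of $z^{-1},\dots,z^{-k}$. For
finite $k$ we let $P$ act on $V_\sigma\otimes\mc P_k$ by $\sigma_{\lam+z}$, and
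denote by $\cW_k(\sigma,\lam)$ the $G$-module of distribution sections of the
associated bundle. Thus $\cW_1=V(\sigma,\lam)$, and multiplication by $z^k$
identifies $\cW_k$ with the Taylor series of length $k$ used in \cite{BO2}. We
put $\cW_\infty=\bigcup_k\cW_k$. The sections supported in $\Lambda$ form the
$\Gamma$-module $\cW^\Lambda_k$. Since $\Gamma$ has a compact classifying space,
its cohomology commutes with these increasing unions.

\subsection{Real hyperbolic spaces}
If $G=\Spin(d+1,1)$, then $M=\Spin(d)$ and $\rho=d/2$. We write weights in an
orthonormal basis $e_0,\dots,e_r$, with $e_0$ dual to $H$. The roots are
$\pm e_i\pm e_j$ and, if $d$ is odd, $\pm e_i$. Let $W$ be the Weyl group. The
entries of $\mu=\mu(\sigma)$ lie all in $\zz$ or all in $\frac12+\zz$. They
satisfy $\mu_1>\dots>\mu_{r-1}>|\mu_r|$, and $\mu_r>0$ if $d$ is odd. For even
$d$, passing to $w\sigma$ changes the sign of $\mu_r$. For odd $d$ we have
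$w\sigma\simeq\sigma$. The infinitesimal character of $V(\sigma,\lam)$ is the
$W$-orbit of
\[v(\sigma,\lam):=(-\lam,\mu_1,\dots,\mu_r),\]
and $\lam$ is special exactly when this vector is regular and integral.

\begin{remark*}
A subgroup of ${\rm SO}_0(d+1,1)$ need not lift to $G$. In that case one takes
representations $\chi$ of its preimage, and pairs $(\sigma,\chi)$ such that the
central element $-1$ acts trivially on $\sigma\otimes\chi$. All modules whose
cohomology is taken below then descend to the given subgroup, and the proofs
are unchanged. In particular the signature operator needs no spin structure.
\end{remark*}

\section{Resonances of the geodesic flow and cohomology}

In this section $G$ is any group as in Theorem \ref{th2}.

\subsection{The resolvent of the flow}
Choose a closed $\Gamma$-invariant convex set $C\subset X$ with smooth strictly
convex boundary, which contains the convex hull of $\Lambda$ in its interior
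$C^\circ$ and has compact quotient. It is obtained by smoothing a neighbourhood
of the hull, see \cite{PaP}. In the co-compact case $C=X$. Put
$Y=\Gamma\backslash C^\circ$. The map $gM\mapsto(gK,gP)$ identifies $G/M$ with
$X\times\pl X$, and the unit sphere bundle of $Y$ with
$U=\Gamma\backslash(C^\circ\times\pl X)$.

We write the geodesic flow as $\varphi^t(gM)=ga_{-t}M$. Its weak unstable
leaves are the sets $X\times\{\xi\}$, with tangent bundle
$G\times_M(\mf a\oplus\mf n)$. The set of points trapped in the past is
$U_+=\Gamma\backslash(C^\circ\times\Lambda)$. Let $E_+^*$ be the conormal bundle
of the leaves over $U_+$, and define $U_-$, $E_-^*$ in the same way for the
reversed flow. The trapped set $U_+\cap U_-$ is compact and hyperbolic, and
$E_+^*$ meets $E_-^*$ only in the zero section.

For a vector bundle $\mc E$ over $\bar U$, let $\mc D(\mc E)$ be the space of
distribution sections over $U$ with support in $U_+$ and wave front set in
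$E_+^*$. Let $\bX$ be a first order operator on $\mc E$ which lifts the
generator of the flow. Fix $\lam_0$, put $T=\bX+\lam_0$, and let
$\Res\subset\mc D(\mc E)$ be the subspace of sections killed by some power of
$T$. We use Theorems 1, 2 and 4 of \cite{DG}, together with the wave front
estimate for the resolvent proved there.

\begin{theorem}{\bf[Dyatlov--Guillarmou]}\label{DG}
The operator $R(\lam)=\int_0^\infty e^{-t(\bX+\lam)}dt$, from
$C_0^\infty(U,\mc E)$ to distributions, continues meromorphically to $\cc$. Its
residue $\Pi$ at $\lam_0$ has finite rank and range $\Res$. Let $R_0$ be the
constant term of its Laurent series, so that $TR_0={\rm Id}-\Pi$. The sets
${\rm WF}'(R_0)$ and ${\rm WF}'(\Pi)$ are contained in the union of
$E_+^*\times E_-^*$ and of the pairs $(\Phi^t\zeta,\zeta)$, $t\geq0$, where
$\Phi^t$ is the cotangent lift of the flow.

Let $\alpha_c$ be the action of $e^{-\ell(c)\bX}$ on a fibre over a closed orbit
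$c$. The sum over all closed orbits
\[\sum_c\frac{\ell(c)}{j(c)}\,
\frac{e^{-\lam\ell(c)}\tr\alpha_c}{|\det({\rm Id}-P(c))|}\]
continues meromorphically to $\cc$ with simple poles, and its residue at
$\lam_0$ is $\dim\Res$.
\end{theorem}

\begin{lemma}\label{bij}
The operator $T$ is bijective on $\mc D(\mc E)/\Res$.
\end{lemma}
\begin{proof}
It is injective by the definition of $\Res$. Let $f\in\mc D(\mc E)$, and let
$\psi\in C_0^\infty(U)$ be equal to $1$ near the trapped set. Backward orbits in
$U_+$ approach the trapped set locally uniformly, and the other backward orbits
never meet $U_+$. Hence
\[u_1:=\int_0^\infty e^{-tT}(1-\psi)f\,dt\]
is locally an integral over a bounded interval. It satisfies
$Tu_1=(1-\psi)f$, and it lies in $\mc D(\mc E)$ because $U_+$ and $E_+^*$ are
invariant.

The distribution $\psi f$ has compact support, and its wave front set avoids
$E_-^*$. By \cite[Theorem 8.2.13]{Ho}, $u_0:=R_0\psi f$ is defined, has wave
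front set in $E_+^*$, and satisfies $Tu_0=\psi f-\Pi\psi f$. The kernel of
$R(\lam)$ is supported in the closure of $\{(\varphi^ty,y):t\geq0\}$ for large
$\Re(\lam)$, and so the same holds for $R_0$. If $(x,y)$ lies in this closure
and $y\in U_+$, then $x\in U_+$: either the times stay bounded and we use the
invariance of $U_+$, or they tend to infinity and $x$ is trapped in the past.
Thus $u_0\in\mc D(\mc E)$, and $T(u_0+u_1)=f$ modulo $\Res$.
\end{proof}

\subsection{The complex of resonant states}
Let $\mc E^q$ be the bundle whose sections are the functions $u$ on $G$ with
values in $V_\chi\otimes V_\sigma\otimes\Lambda^q\mf n^*$ such that
\[u(\gamma gm)=\chi(\gamma)\otimes(\sigma\otimes\Ad^*)(m)^{-1}\,u(g).\]
The differential of the Lie algebra $\mf n$ is a differential operator from
$\mc E^q$ to $\mc E^{q+1}$. It makes $\mc D^q:=\mc D(\mc E^q)$ into a complex,
and it commutes with
\[\bX:=-H-{\rm ad}^*(H)-\rho.\]
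So the spaces $\Res^q\subset\mc D^q$ form a finite-dimensional subcomplex. Let
$\mc H^q$ be its cohomology. The operator $T$ acts nilpotently on $\mc H^q$.

\begin{lemma}\label{order}
The function $Z_\Gamma(\sigma,\chi,\cdot)$ is meromorphic on $\cc$, and its
order at $\lam_0$ is $\sum_q(-1)^q\dim\mc H^q$.
\end{lemma}
\begin{proof}
We have $(e^{-t\bX}u)(g)=e^{\rho t}\Ad^*(a_t)u(ga_t)$. The closed orbit of
$[\gamma]$ passes through a point $g$ with $\gamma g=gm_\gamma a_\ell$, where
$\ell=\ell(\gamma)$. Since $\mf n^*\simeq\bar{\mf n}$, the trace of $\alpha_c$
on $\mc E^q$ is
\[e^{\rho\ell}\,\tr\chi(\gamma)\,\tr\sigma(m_\gamma)\,
\tr\Lambda^q\big(\Ad(m_\gamma a_\ell)|_{\bar{\mf n}}\big).\]
By \eqref{Dgamma}, the alternating sum of these traces is
$\tr\chi(\gamma)\tr\sigma(m_\gamma)D(\gamma)$. So the alternating sum of the
series of Theorem \ref{DG} is $\pl_\lam\log Z_\Gamma$. It has simple poles, and
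its residue at $\lam_0$ is the integer
$\sum(-1)^q\dim\Res^q=\sum(-1)^q\dim\mc H^q$.
\end{proof}

\subsection{Cohomology of $\Gamma$}
\begin{proposition}\label{les}
For finite $k$, with $\cW_k^\Lambda=\cW_k^\Lambda(\sigma,\lam_0)$, there is a
long exact sequence
\[\cdots\to H^q(\Gamma,\cW_k^\Lambda\otimes\chi)\to\mc H^q\otimes\mc P_k
\xrightarrow{\,T+z\,}\mc H^q\otimes\mc P_k\to
H^{q+1}(\Gamma,\cW_k^\Lambda\otimes\chi)\to\cdots\]
It is compatible with increasing $k$, and with the action of the centre
$\mc Z(\mf g)$ of the enveloping algebra by right differentiation.
\end{proposition}
\begin{proof}
Pull back to $X\times\pl X$ the bundle which defines $\cW_k$, and twist it by
$\chi$. Its sections can be differentiated along the leaves. For an open set
$O\subset Y$, let $\mc A^q(O)$ be the space of leafwise $q$-forms with values
in this bundle, over the sphere bundle of $O$, whose coefficients are
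distributions with support in $U_+$ and wave front set in $E_+^*$. The
$\mc A^q$ are sheaves of $C^\infty(Y)$-modules, hence fine.

Over a small coordinate ball $O$ the sphere bundle is $O\times\pl X$, with
coordinates $(x,\xi)$, and the differential is the exterior derivative in $x$.
The wave front condition allows only covectors with zero $x$-component. The
homotopy operator of the Poincar\'e lemma is the composition of three maps: the
pull-back by $(t,x,\xi)\mapsto(tx,\xi)$ followed by contraction with $\pl_t$,
the product with the indicator function of $[0,1]$, and the integral in $t$. By
\cite[Section 8.2]{Ho} these are defined on our class. After the first two the
covectors have zero $x$-component, so the composition preserves the wave front
condition. It also preserves the support condition $\xi\in\Lambda$. Hence
$\mc A^\bullet$ is exact in positive degrees. Its closed sections of degree $0$
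are independent of $x$, and form the local system with fibre
$\cW^\Lambda_k\otimes\chi$. Since $Y$ is aspherical, $\mc A^\bullet(Y)$ computes
$H^*(\Gamma,\cW_k^\Lambda\otimes\chi)$.

In terms of functions on $G$, the complex $\mc A^\bullet(Y)$ consists of
$M$-invariant cochains of the Lie algebra $\mf a\oplus\mf n$. On
$\mf n$-cochains the element $H$ acts by
\[H+{\rm ad}^*(H)+\rho-\lam_0-z=-(T+z).\]
Separating the terms which contain the form dual to $H$, we see that
$\mc A^\bullet(Y)$ is the mapping cone of $T+z$ on
$\mc D^\bullet\otimes\mc P_k$, up to signs and a shift. The operator $z$ is
nilpotent and commutes with $T$. By Lemma \ref{bij}, $T+z$ is therefore
bijective on $(\mc D^q/\Res^q)\otimes\mc P_k$. So the cone has the same
cohomology as the cone on $\Res^\bullet\otimes\mc P_k$, and this gives the
sequence. All the maps used commute with $\mc Z(\mf g)$ and with the inclusions
$\mc P_k\subset\mc P_{k+1}$.
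\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
The kernel of $T+z$ on $\mc H^q\otimes\mc P_k$ consists of the sums
$\sum_{i=1}^kz^{-i}(-T)^{i-1}h$ with $T^kh=0$. Let $\kappa^q_k$ be its
dimension. For finite $k$ the cokernel has the same dimension, so
$h^q_k=\kappa^q_k+\kappa_k^{q-1}$. Therefore
\[\sum_q(-1)^qh^q_k=0,\qquad
-\sum_q(-1)^q\,q\,h^q_k=\sum_q(-1)^q\kappa^q_k,\]
and $\kappa^q_k=\dim\mc H^q$ for large $k$. On $\mc H^q\otimes\mc P_\infty$ the
operator $T+z$ is onto, because $z$ is onto and $T$ is nilpotent. In the limit
$k\to\infty$ we get an isomorphism of $\mc Z(\mf g)$-modules
\begin{equation}\label{iso}
H^q(\Gamma,\cW^\Lambda_\infty(\sigma,\lam_0)\otimes\chi)\simeq\mc H^q.
\end{equation}
Lemma \ref{order} completes the proof.
\end{proof}

\begin{remark*}
If the resolvents on the bundles $\mc E^q$ have at most simple poles at
$\lam_0$, then $T=0$ on $\mc H^q$ and one can take $k=1$. This is Patterson's
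original formula.
\end{remark*}

\section{The divisor on real hyperbolic manifolds}

From now on $G=\Spin(d+1,1)$ with $d\geq2$. We call a $\Gamma$-module $\mc M$
\emph{acyclic} if $H^j(\Gamma,\mc M\otimes\chi)=0$ for all $j\geq1$ and all
finite-dimensional $\chi$, unitary or not.

\subsection{A vanishing result}
We first pass from the limit set to the whole sphere, where $G$ acts.

\begin{lemma}\label{sphere}
For $j\geq1$ one has $H^j(\Gamma,\cW_\infty^\Lambda\otimes\chi)\simeq
H^j(\Gamma,\cW_\infty\otimes\chi)$.
\end{lemma}
\begin{proof}
Put $Q_k=(\cW_k/\cW^\Lambda_k)\otimes\chi$. By Proposition \ref{extend},
$H^j(\Gamma,Q_k)=0$ for $j\geq1$ and finite $k$, hence also for $k=\infty$. It
remains to show that the connecting map
$H^0(\Gamma,Q_\infty)\to H^1(\Gamma,\cW_\infty^\Lambda\otimes\chi)$ is zero. It
commutes with $z$. The exact sequence
$0\to Q_1\to Q_\infty\xrightarrow{z}Q_\infty\to0$ shows that $z$ is onto on its
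source. Its target is finite-dimensional by Theorem \ref{th2}, so $z$ is
nilpotent there. The image is therefore zero.
\end{proof}

\begin{lemma}\label{top}
The module $\cW_\infty(\sigma,\lam)$ is acyclic if $\lam$ is not special and
$\Re(\lam)\geq0$. It is also acyclic if $\lam$ is special and
$p(\sigma,\lam)=0$.
\end{lemma}
\begin{proof}
Suppose that it is not acyclic. By Lemma \ref{sphere} and \eqref{iso},
$\mc H^j\neq0$ at $\lam_0=\lam$ for some $j\geq1$ and some $\chi$. The algebra
$\mc Z(\mf g)$ acts on $\cW_\infty(\sigma,\lam)$ with a single generalized
eigenvalue $\vartheta$. So $\Res^j$ contains a nonzero generalized
$\vartheta$-eigenvector $\omega$.

Consider the $M$-finite, $\Gamma$-equivariant distributions with values in
$V_\chi$ on the preimage of $U$ in $G$ which satisfy our support and wave front
conditions. Let $\mc R_k$ be the subspace of generalized
$\vartheta$-eigenvectors killed by a power of $H-\lam+\rho-k$. Since
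${\rm ad}\,H={\rm Id}$ on $\mf n$, the components of $\omega$ lie in $\mc R_j$,
and $\mf n\mc R_k\subset\mc R_{k+1}$. If $\mc R_k\neq0$, then $\Res^0\neq0$ at
the point $\lam+k$ for some representation $\sigma'$ of $M$. This is impossible
for large $k$, because the series of Theorem \ref{DG} converges in a half-plane
independent of $\sigma'$.

Take the largest $k\geq j$ with $\mc R_k\neq0$. This space is killed by
$\mf n$, and it contains an irreducible $M$-module of eigenvectors of $H$. By
Harish-Chandra's homomorphism, $\mc Z(\mf g)$ acts on that module as it does on
$V(\sigma',\lam+k)$, for a suitable $\sigma'$. Hence
\[v(\sigma',\lam+k)\in W\,v(\sigma,\lam),\qquad k\geq1.\]
If $\lam$ is special and $p=0$, this is absurd, since $\lam+k$ exceeds the
absolute values of all entries of $v(\sigma,\lam)$. In the other case,
$\Re(\lam)\geq0$ excludes $\lam+k=\pm\lam$. So $\lam+k=\pm\mu_i$ for some $i$,
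and $\lam\in\mu_1+\zz$. As $\lam$ is not special, it belongs to $L(\sigma)$.
Then $\mu(\sigma')$ has two entries of absolute value $|\lam|$, or $d$ is odd
and it has a zero entry. Neither is possible.
\end{proof}

\subsection{Intertwining operators}
The Knapp--Stein operators
$J(\sigma,\lam):V(\sigma,\lam)\to V(w\sigma,-\lam)$ form a meromorphic family of
continuous $G$-maps, and $J(w\sigma,-\lam)J(\sigma,\lam)$ is a nonzero
meromorphic scalar \cite{KS}. The $K$-types of $V(\sigma,\lam)$ have
multiplicity one. Their highest weights $(\tau_1,\tau_2,\dots)$ are those which
interlace the highest weight of $\sigma$. By Branson--\'Olafsson--\O rsted
\cite{BOO}, if the $K$-types $\tau$ and $\tau+e_a$ both occur, the eigenvalue of
$J(\sigma,\lam)$ on the second divided by its eigenvalue on the first is a
nonzero constant times
\begin{equation}\label{ratio}
\frac{c+\lam}{c-\lam},\qquad c=\tau_a+\frac d2+1-a.
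\end{equation}
We normalize $J$ to have eigenvalue $1$ on one $K$-type with $\tau_1$ minimal.

\begin{lemma}\label{inter}
Let $\Re(\lam_0)<0$. If $\lam_0$ is not special, then $J(\sigma,\lam)$ and its
inverse are holomorphic at $\lam_0$, and
$\cW_\infty(\sigma,\lam_0)\simeq\cW_\infty(w\sigma,-\lam_0)$. If $\lam_0$ is
special and $p(\sigma,\lam_0)=d$, there is an exact sequence of $G$-modules
\[0\to F(\sigma,\lam_0)\to\cW_\infty(w\sigma,-\lam_0)\to
\cW_\infty(\sigma,\lam_0)\to0.\]
\end{lemma}
\begin{proof}
The interlacing inequalities show that the numbers $c$ in \eqref{ratio} lie in
$\mu_1+\zz$ and differ from all $\pm\mu_i$. They also give $c>|\mu_1|$ if $a=1$,
and $|c|<|\mu_1|$ if $a>1$. The order of a pole of a meromorphic family of
continuous operators can be read on $K$-finite vectors, since these are dense.
If $\lam_0$ is not special, every ratio \eqref{ratio} is finite and nonzero at
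$\lam_0$. This proves the first assertion.

In the second case $\lam_0<-|\mu_1|$. The only ratios which vanish or blow up
are those with $a=1$ and $c=-\lam_0$, and they have a simple zero. So $J$ is
holomorphic at $\lam_0$ and $J^{-1}$ has a simple pole. The image of
$J(\sigma,\lam_0)$ is the sum of the finitely many $K$-types with
$\tau_1\leq-\lam_0-d/2$. By its infinitesimal character and multiplicity one,
it is $F$.

Let $\mc O$ and $\mc O'$ be the $G$-modules of formal power series in $z$ with
values in $V(\sigma,\lam_0+z)$ and $V(w\sigma,-\lam_0-z)$. Let $\mc L'$ be the
module of formal Laurent series corresponding to $\mc O'$. We have shown that
$z\mc O'\subset J\mc O\subset\mc O'$ and $J\mc O/z\mc O'\simeq F$. Since
$\mc L'/z\mc O'\simeq\cW_\infty(w\sigma,-\lam_0)$ and
$\mc L'/J\mc O\simeq\cW_\infty(\sigma,\lam_0)$, the sequence follows.
\end{proof}

Since $L(w\sigma)=L(\sigma)=-L(\sigma)$, Lemmas \ref{top} and \ref{inter} show
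that
\begin{equation}\label{nonspecial}
\cW_\infty(\sigma,\lam)\text{ is acyclic whenever $\lam$ is not special.}
\end{equation}

\subsection{Wall crossing}
The next lemma is an instance of the translation principle \cite{Ja}.

\begin{lemma}\label{wall}
Let $\lam$ be special for $\sigma$, with $p(\sigma,\lam)<d$. There are $\sigma'$
and a special point $\lam'$ with $p(\sigma',\lam')=p(\sigma,\lam)+1$ and
$F(\sigma',\lam')=F(\sigma,\lam)$, and an exact sequence
\[0\to\cW_\infty(\sigma',\lam')\to\mc M\to\cW_\infty(\sigma,\lam)\to0\]
in which $\mc M$ is acyclic.
\end{lemma}
\begin{proof}
Let $x$ be the largest term of $L(\sigma)$ below $\lam$. If
$x=\epsilon\mu_i$ with $\epsilon=\pm1$, put $\beta=e_0+\epsilon e_i$. Otherwise
$x$ is the extra term $0$, and we put $\beta=e_0$. Let $v=v(\sigma,\lam)$, and
let $v'$ be its reflection in $\beta$. In the first case $v'$ is obtained by
replacing $\lam$ by $\lam'=x$ and $\mu_i$ by $\epsilon\lam$. In the second case
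$\lam$ is replaced by $\lam'=-\lam$.

The list $L(\sigma)$ is symmetric and has no term strictly between $x$ and
$\lam$. Hence every root other than $\pm\beta$ has the same sign on $v$ and on
$v'$. In particular $v'=v(\sigma',\lam')$ for some $\sigma'$, and
$\lam'<\lam$. We have $p(\sigma',\lam')=p(\sigma,\lam)+1$. This is clear in the
second case. In the first, the terms $\pm x$ of the list are replaced by
$\pm\lam$; now $\lam>\lam'$, and $-\lam>\lam'$ is equivalent to $-x>\lam$.

The vector $u=v+v'$ has integer entries. It lies in the closure of the chamber
of $v$, and $\pm\beta$ are the only roots orthogonal to it. So
$u=v(\sigma'',\lam'')$ for some $\sigma''$, and $\lam''$ is not special. Let
$F''$ be the irreducible representation with extreme weight $-v'$. Every weight
$\nu$ of $F''$ satisfies $|\nu|\leq|v'|$. On the other hand, for $y\in Wv$ we
have $|y-u|\geq|v-u|=|v'|$, with equality only for $y=v$ and $y=v'$. Thus the
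weights with $u+\nu\in Wv$ are $-v'$ and $-v$. Both are extreme, so both have
multiplicity one.

Filter the $P$-module $\sigma''_{\lam''}\otimes F''$ with irreducible quotients,
the larger weights of $A$ coming first. By the Brauer--Klimyk formula for $M$,
exactly two quotients have their parameter in $Wv$. They are $\sigma'_{\lam'}$
and $\sigma_\lam$, in this order. This induces a filtration of
$\cW_\infty(\sigma'',\lam'')\otimes F''$ whose quotients are the corresponding
modules $\cW_\infty$. Let $\mc M$ be the direct summand on which $\mc Z(\mf g)$
has the generalized infinitesimal character $Wv$. It fits into the stated
sequence. It is acyclic by \eqref{nonspecial}, applied with the twists
$F''\otimes\chi$.
\end{proof}

\begin{proposition}\label{higher}
If $\lam$ is special, then for $j\geq1$
\[H^j(\Gamma,\cW^\Lambda_\infty(\sigma,\lam)\otimes\chi)\simeq
H^{d+1-p+j}(\Gamma,F\otimes\chi).\]
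If $\lam$ is not special, the left-hand side vanishes for $j\geq1$.
\end{proposition}
\begin{proof}
By Lemma \ref{sphere} we may replace $\cW^\Lambda_\infty$ by $\cW_\infty$, and
the second assertion is then \eqref{nonspecial}. If $p=d$, the middle term of
the sequence in Lemma \ref{inter} is acyclic by Lemma \ref{top}, which gives the
result. If $p<d$, Lemma \ref{wall} gives
$H^j(\Gamma,\cW_\infty(\sigma,\lam)\otimes\chi)\simeq
H^{j+1}(\Gamma,\cW_\infty(\sigma',\lam')\otimes\chi)$. We conclude by descending
induction on $p$.
\end{proof}

\subsection{Unitary twists and scattering poles}
The following square integrability argument is classical, compare
\cite[Section 7]{BO3}.

\begin{lemma}\label{unitary}
Let $\chi$ be unitary and $\Re(\lam)>0$. If $m(\sigma,\chi,\lam)\neq0$, then
$\lam$ is real and $w\sigma\simeq\sigma$.
\end{lemma}
\begin{proof}
Since $z$ is locally nilpotent, there is a nonzero invariant
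$f\in\cW^\Lambda_1\otimes\chi$. For a smooth vector $\phi$ of the dual
principal series $V(\sigma^*,-\lam)$, put $c_\phi(g)=\langle f,g\phi\rangle$.
These functions are $\Gamma$-equivariant and not all zero, and their right
derivatives are of the same form.

Choose a fundamental domain whose closure in $X\cup\pl X$ avoids $\Lambda$. Let
$gK$ lie in it, at distance $t$ from the origin. For $k\in K$ representing a
point near $\Lambda$, the $A$-component of $g^{-1}k$ is $a_{t+O(1)}$. So
$g\phi$ is $O(e^{-(\Re(\lam)+\rho)t})$ near $\Lambda$, with all its derivatives,
and $c_\phi(g)$ obeys the same bound. Volumes grow like $e^{2\rho t}$. Hence the
$c_\phi$ are smooth vectors of $L^2(\Gamma\backslash G,\chi)$.

The adjoint of an element of $\mc Z(\mf g)$ therefore acts on them by the
complex conjugate scalar. This means that $(\lam,\mu)$ and $(-\bar\lam,\mu)$ are
$W$-conjugate. Comparing the sums of squares of the entries shows that $\lam$ is
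real. For even $d$, comparing their products then gives $\mu_r=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
The formula for the order follows from Theorem \ref{th2} and Proposition
\ref{higher}. Let $\chi$ be unitary. The element $\gamma^{-1}$ is conjugate to
$wm_\gamma^{-1}w^{-1}a_{\ell(\gamma)}$. Replacing $\gamma$ by $\gamma^{-1}$ in
\eqref{defZ} gives
\begin{equation}\label{conj}
Z_\Gamma(w\sigma,\chi,\lam)=\overline{Z_\Gamma(\sigma,\chi,\bar\lam)}.
\end{equation}
So the two functions have the same order at each real point. A non-real point is
not special, and the order of their quotient there is
$m(\sigma,\chi,\lam_0)-m(w\sigma,\chi,\lam_0)$. This vanishes for
$\Re(\lam_0)>0$ by Lemma \ref{unitary}.
\end{proof}

Suppose that $\Omega\neq\varnothing$. Let ${\rm res}$ be the restriction from
invariant elements of $V(\sigma,\lam)\otimes\chi$ to distributions on
$\Gamma\backslash\Omega$. Bunke and Olbrich \cite{BO3} constructed a meromorphic
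right inverse ${\rm ext}(\sigma,\lam)$, whose Poisson transforms are the
Eisenstein series. The scattering operator is
$S(\sigma,\lam)={\rm res}\circ J(\sigma,\lam)\circ{\rm ext}(\sigma,\lam)$.

\begin{proposition}\label{scatt}
Let $\chi$ be unitary and let $\lam_0\notin\rr$ have negative real part. Then
$S(w\sigma,-\lam)$ is holomorphic at $\lam_0$, and $m(\sigma,\chi,\lam_0)$ is
its null multiplicity there. That is, it is the dimension of the space of polar
parts $\phi(\lam)$ at $\lam_0$ for which $S(w\sigma,-\lam)\phi(\lam)$ is
holomorphic.
\end{proposition}
\begin{proof}
By Lemma \ref{unitary}, ${\rm res}$ is injective on
$H^0(\Gamma,\cW_\infty(w\sigma,-\lam_0)\otimes\chi)$. The polar part of
${\rm ext}(w\sigma,-\lam)$, applied to any holomorphic family, lies in the
kernel of ${\rm res}$. So ${\rm ext}(w\sigma,-\lam)$ is holomorphic at
$\lam_0$, and it identifies this $H^0$ with the space of all polar parts on
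$\Gamma\backslash\Omega$. By \eqref{ratio}, $J(w\sigma,-\lam)$ maps the same
$H^0$ isomorphically onto
$H^0(\Gamma,\cW_\infty(\sigma,\lam_0)\otimes\chi)$. The kernel of ${\rm res}$ on
the latter space has dimension $m(\sigma,\chi,\lam_0)$.
\end{proof}

\begin{remark*}
For the half-spin representations, these null multiplicities are identified in
\cite[Section 6]{GMP} with the ranks of the residues of $(D\pm i\lam)^{-1}$. We
do not study such resolvents for other bundles.
\end{remark*}

\section{Zeta function of odd type and eta invariant}

In this section $d=2n$ and $\chi$ is unitary.

\subsection{Locally homogeneous Dirac operators}
Let $(\tau,V)$ be a finite-dimensional unitary representation of $K$. Let
$\cl:\mf p\to{\rm End}(V)$ be a $K$-equivariant Clifford multiplication, with
$\cl(E)^*=-\cl(E)$ and $\cl(E)^2=-|E|^2$. Choose an orthonormal basis
$E_0=H,E_1,\dots,E_d$ of $\mf p$. The operator $D=\sum\cl(E_i)E_i$ acts on
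functions on $G$ with $u(\gamma gk)=\chi(\gamma)\otimes\tau(k)^{-1}u(g)$. Let
$\sigma_\pm$ be the representations of $M$ on $\ker(\cl(H)\mp i)$. Formula
\eqref{defZ} makes sense for reducible $\sigma$, and we set
\begin{equation}\label{defZD}
Z^o_D(\lam):=Z_\Gamma(\sigma_+,\chi,\lam)/Z_\Gamma(\sigma_-,\chi,\lam).
\end{equation}
Since $\Ad(w)H=-H$, we have $\sigma_-\simeq w\sigma_+$. By Theorem \ref{th1},
$Z^o_D$ has no zero or pole in $\rr\cup\{\Re(\lam)>0\}$.

For odd $n$, the odd signature operator is of this form with
$V=\Lambda^{\rm odd}\mf p_\cc$. As an $M$-module, $V$ is the sum of the spaces
$\Lambda^q(H^\perp)$, $0\leq q\leq2n$, and $\cl(H)$ exchanges the degrees $q$
and $2n-q$ by the Hodge star, up to sign. Only $q=n$ contributes to the
difference of $\sigma_+$ and $\sigma_-$. So $Z^o_A$ is Millson's function, the
two halves of $\Lambda^n(H^\perp)$ being labelled by the eigenvalues of
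$\cl(H)$.

\subsection{The odd heat trace}
The next formula appears in \cite{Mi,MS} for compact quotients, and in
\cite{GMP} for spinors and forms. We include a proof, which also fixes the
signs.

\begin{proposition}\label{heat}
The local trace of $De^{-tD^2}$ is integrable on $X_\Gamma$, and
\[\Tr(De^{-tD^2})=\frac{2\pi i}{(4\pi t)^{3/2}}\sum_{[\gamma]\neq1}
\frac{\ell(\gamma)^2\tr\chi(\gamma)}{j(\gamma)D(\gamma)}
\big(\tr\sigma_+(m_\gamma)-\tr\sigma_-(m_\gamma)\big)
e^{-\ell(\gamma)^2/4t}.\]
\end{proposition}
\begin{proof}
Let $k_t(g^{-1}g')$ be the kernel of $De^{-tD^2}$ on $X$. For fixed $t$ it has
Gaussian decay in the distance. The local trace on $X_\Gamma$ is
$\sum_\gamma\tr\chi(\gamma)\tr k_t(g^{-1}\gamma g)$. Composition with the Cartan
involution anticommutes with $D$, so $k_t(1)=0$. If a point $y$ is at distance
$R$ from the axis of $\gamma\neq1$, then
$\sinh(d(y,\gamma y)/2)\geq\cosh(R)\sinh(\ell(\gamma)/2)$. Hence
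$d(y,\gamma y)\geq\max(\ell(\gamma),2R-c)$, with $c$ independent of $\gamma$. It
follows that the sum over $[\gamma]\neq1$ of the integrals of
$|k_t(g^{-1}\gamma g)|$ over $\Gamma_\gamma\backslash X$ is finite, where
$\Gamma_\gamma$ is the centralizer. This proves integrability and allows us to
unfold.

Write $E_i=Y_i-Z_i$ with $Y_i\in\mf n$ and $Z_i\in\mf k$, for $i\geq1$. The
operators $\tau'_i=\tau(Z_i)+\frac12\cl(H)\cl(E_i)$ are skew-adjoint and commute
with Clifford multiplication. On sections of the form
$u(na_x)=e^{\rho x}\psi(x)$, the operator $D$ acts on $\psi$ as
\[D_0=\cl(H)\pl_x+B,\qquad B=\sum_{i\geq1}\cl(E_i)\tau_i'.\]
The matrix $B$ is self-adjoint, commutes with $M$ and anticommutes with
$\cl(H)$. So $D_0^2=-\pl_x^2+B^2$. The volume element at $na_x$ is
$e^{-2\rho x}dn\,dx$. Comparing the kernels of $De^{-tD^2}$ and
$D_0e^{-tD_0^2}$ gives
\begin{equation}\label{abel}
e^{-\rho x}\int_Nk_t(na_x)\,dn=\Big(\frac{x}{2t}\cl(H)+B\Big)e^{-tB^2}\,
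\frac{e^{-x^2/4t}}{\sqrt{4\pi t}}.
\end{equation}

Now let $\gamma=ma_\ell$. The points $a_xnK$ with $0\leq x<\ell/j(\gamma)$ form
a fundamental domain for $\Gamma_\gamma$, with volume element $dx\,dn$. We have
$n^{-1}\gamma n=n'a_\ell m$, where $n\mapsto n'$ has Jacobian
$e^{\rho\ell}D(\gamma)$, and $k_t(gm)=k_t(g)\tau(m)$. So the integral of
$\tr k_t(g^{-1}\gamma g)$ is $\ell/(j(\gamma)D(\gamma))$ times the trace of
\eqref{abel} at $x=\ell$, composed with $\tau(m)$. The term $Be^{-tB^2}\tau(m)$
exchanges $\sigma_+$ and $\sigma_-$, so its trace is zero. On each nonzero
eigenspace of $B^2$, the matrix $B$ is an $M$-isomorphism between the two
halves. Hence
$\tr(\cl(H)e^{-tB^2}\tau(m))=i(\tr\sigma_+(m)-\tr\sigma_-(m))$, and the formula
follows.
\end{proof}

\subsection{Eta invariant}
When $\delta_\Gamma\geq0$, estimating the series in Proposition \ref{heat} term
by term does not give the required decay as $t\to\infty$. We obtain it from the
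divisor.

\begin{proof}[Proof of Theorem \ref{th3}]
Put $f=\pl_\lam\log Z_D^o$. This function is holomorphic near
$\{0\}\cup\{\Re(\lam)>0\}$. For large $c$ it is given on $\{\Re(\lam)\geq c\}$
by its Dirichlet series, and decays exponentially in $\Re(\lam)$ there. We have
\[\frac1{2\pi i}\int_{\Re(\lam)=c}\lam e^{t\lam^2-\lam\ell}\,d\lam
=\frac{\ell}{2t}\,\frac{e^{-\ell^2/4t}}{\sqrt{4\pi t}}.\]
Proposition \ref{heat} therefore says that
\[\Tr(De^{-tD^2})=\frac1{2\pi}\int_{\Re(\lam)=c}\lam e^{t\lam^2}f(\lam)\,d\lam
=\frac1{2\pi}\int_{\mc C}\lam e^{t\lam^2}f(\lam)\,d\lam,\]
where $\mc C$ is the union of the two rays $\arg\lam=\pm\pi/3$, oriented
upwards. The deformation is allowed because, between the two contours, $f$ is
holomorphic and bounded and $e^{t\lam^2}$ decays at infinity.

On $\mc C$ we have $\Re(\lam^2)=-|\lam|^2/2$ and $f(\lam)=f(0)+O(|\lam|)$. Since
$\int_{\mc C}\lam e^{t\lam^2}d\lam=0$, the trace is $O(t^{-3/2})$. Since $f$ is
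integrable on $\mc C$, the double integral for $\eta(D)$ converges absolutely,
and
\[\eta(D)=\frac1{2\pi}\int_{\mc C}\frac{\lam}{\sqrt{-\lam^2}}\,f(\lam)\,d\lam\]
with the principal square root. The fraction equals $i$ on the upper ray and
$-i$ on the lower one. Each ray contributes $-i\log Z^o_D(0)$ to the integral,
which proves the formula.
\end{proof}

\section{The eta invariant on Schottky space}\label{s:schottky}

\subsection{Zograf's function}
The Schottky space $\mf S_g$ is a connected complex manifold, whose points are
marked Schottky groups $\Gamma\subset{\rm PSL}(2,\cc)$ up to conjugation. Let
$q_\gamma$ be the multiplier of $\gamma\in\Gamma$, with $0<|q_\gamma|<1$. We use
the following result, for which see \cite{Zo,MT} and \cite[Section 7]{GMP}.

\begin{theorem}{\bf[Zograf]}
There are a holomorphic function $\Phi$ on $\mf S_g$ and a constant $c_g$ such
that
\begin{equation}\label{zograf}
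\frac{{\rm Det}\,\Delta}{\det{\rm Im}\,\tau}=c_g\,e^{-S/12\pi}\,|\Phi|^2.
\end{equation}
If $\delta_\Gamma<0$, then
$\Phi=\prod_{[\gamma]}\prod_{k\geq1}(1-q_\gamma^k)$, where $[\gamma]$ runs over
the primitive conjugacy classes.
\end{theorem}

In particular $\Phi$ never vanishes. For $\epsilon\in\{0,1\}$ and large
$\Re(s)$, put
\[Z_\epsilon(s):=\exp\Big(-\sum_{[\gamma]\neq1}
\frac{q_\gamma^\epsilon\,|q_\gamma|^{s}}{j(\gamma)\,|1-q_\gamma|^2}\Big).\]
Here $|q_\gamma|=e^{-\ell(\gamma)}$ and
$D(\gamma)=|1-q_\gamma|^2/|q_\gamma|$. We give the upper half-space its standard
orientation. The operator $\cl(H)$ of the signature operator then acts on
$H^\perp$ by rotation through $\pi/2$, and $m_\gamma$ acts on its $-i$
eigenspace by $q_\gamma/|q_\gamma|$. So $Z_1(\lam)$ is the Selberg zeta function
of this character of $M$, and by \eqref{conj}
\begin{equation}\label{ZA}
Z^o_A(\lam)=\overline{Z_1(\bar\lam)}/Z_1(\lam).
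\end{equation}

\subsection{Dependence on the group}
\begin{lemma}\label{analytic}
The functions $Z_\epsilon(s)$ are entire in $s$, and real analytic in
$(s,\Gamma)\in\cc\times\mf S_g$.
\end{lemma}
\begin{proof}
We use transfer operators as in \cite{Ru,GLZ}. Near a given point of $\mf S_g$,
after a conjugation, there are bounded Jordan domains $D_a$,
$a=\pm1,\dots,\pm g$, with disjoint closures and the following property. For
$b\neq-a$, the generator $\gamma_a=\gamma_{-a}^{-1}$ maps the closure of $D_b$
into $D_a$. Let $D_a^*$ be the complex conjugate domain and
$\gamma_a^*(y)=\overline{\gamma_a(\bar y)}$. On the direct sum of the Bergman
spaces of the sets $D_a\times D_a^*$, define
\[(\mc Lf)_b(x,y)=\sum_{a\neq-b}\gamma_a'(x)^{\epsilon+s/2}\,
(\gamma_a^*)'(y)^{s/2}\,f_a(\gamma_ax,\gamma_a^*y),\]
with conjugate branches of the two logarithms. This operator is of trace class.
It depends holomorphically on $s$ and on the coefficients of the $\gamma_a$ and
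$\gamma_a^*$, taken as independent variables. By the fixed point formula,
$\Tr\mc L^k$ is the sum of $q_\gamma^\epsilon|q_\gamma|^s|1-q_\gamma|^{-2}$ over
the cyclically reduced words $\gamma$ of length $k$. A conjugacy class of such
words has $k/j(\gamma)$ elements. Hence $Z_\epsilon(s)=\det({\rm Id}-\mc L)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th4}]
The limit set has dimension less than $2$. So the series for $Z_0(2)$ always
converges, and $Z_0(2)>0$. If $\delta_\Gamma<0$, the series for $Z_1(0)$
converges too. The identity $(q-|q|^2)/|1-q|^2=q/(1-q)$ then gives
\begin{equation}\label{factor}
Z_1(0)=\Phi\,Z_0(2).
\end{equation}
The set $\{\delta_\Gamma<0\}$ has nonempty interior, as one sees by taking
groups bounded by small circles. By Lemma \ref{analytic} and connectedness,
\eqref{factor} holds on all of $\mf S_g$. In particular $Z_1(0)\neq0$.

Next, $Z_1(\lam)\neq0$ for $\lam>0$. Indeed $|\mu_1|=1$ here, so the resonance
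multiplicity vanishes by Lemma \ref{unitary}. A positive special point has
$p=0$, so the Betti numbers in Theorem \ref{th1} have degree at least $4$ and
vanish as well.

We can therefore continue $\log Z_1(\lam)$ along the real axis from $+\infty$
to $0$. For large $\lam$ it is given by a series which converges locally
uniformly in $\Gamma$. By Lemma \ref{analytic}, $\log Z_1(0)$ is thus continuous
on $\mf S_g$. By \eqref{factor}, the function
$\log\Phi:=\log Z_1(0)-\log Z_0(2)$ is a continuous logarithm of $\Phi$, and so
it is holomorphic. Theorem \ref{th3} and \eqref{ZA} give
\[\eta(A)=-\frac2\pi\,{\rm Im}\log Z_1(0)=-\frac2\pi\,{\rm Im}\log\Phi.\]
This proves the first two assertions. By \eqref{zograf}, the function displayed
in the theorem equals $c_g\Phi^2$.
\end{proof}

\appendix
\section{Cohomology of extendible distributions}

We prove here the vanishing used in Lemma \ref{sphere}. Triangulate the convex
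set $C\subset\hh^{d+1}$ in a $\Gamma$-invariant way. Its simplicial chain
complex $C_\bullet$ is a finite free resolution of $\cc$ over $\cc\Gamma$. We
give it the $\ell^1$ norm, fix a vertex $o$, and write $|\gamma|=d(o,\gamma o)$.

\begin{lemma}\label{contract}
There are linear maps $s:C_j\to C_{j+1}$, $j\geq0$, with
$\pl s+s\pl={\rm Id}$ in positive degrees, and a constant $c$ with the following
property. If a simplex $e$ is at distance $R$ from $o$, then $se$ is supported
within distance $c(1+R)$ of $o$ and $\|se\|\leq ce^{cR}$.
\end{lemma}
\begin{proof}
Balls of $C$ are convex, and there are finitely many simplices modulo $\Gamma$.
Hence there is $c_0$ such that every reduced cycle in a ball of radius $R$
bounds a chain in the concentric ball of radius $R+c_0$. The norm of the chain
can be taken at most a constant, depending only on $R$, times that of the cycle.

Let $f:C\to C$ move each point a distance $L$ towards $o$, stopping at $o$. This
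map is $1$-Lipschitz. Filling cycles by induction on the dimension, we obtain a
chain map $f_\#$ preserving the augmentation and a map $b$ with
$\pl b+b\pl={\rm Id}-f_\#$, both bounded in norm. The chain $f_\#e$ lies within
a distance $c_1$ of $f(e)$, with $c_1$ independent of $L$. The chain $be$ lies
within a bounded distance of $e$. We can arrange that $bo=0$, and that $f_\#$
sends the vertices of the ball $B(o,L)$ to $o$ and kills its other simplices.

Take $L$ large compared with $c_1$ and with the size of the simplices. Then each
application of $f_\#$ brings a simplex at least one unit closer to $o$, until it
lies in $B(o,L)$. So $s=\sum_{k\geq0}bf_\#^k$ has $O(1+R)$ nonzero terms on $e$,
and it has the required properties.
\end{proof}

\begin{proposition}\label{extend}
Let $\mc E$ be a homogeneous vector bundle of finite rank over $\pl X$. Let $Q$
be the space of restrictions to $\Omega$ of distribution sections of
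$\mc E\otimes\chi$. Then $H^j(\Gamma,Q)=0$ for $j\geq1$.
\end{proposition}
\begin{proof}
We may assume $\Omega\neq\varnothing$. Choose $\theta\in C_0^\infty(\Omega)$
whose translates $\theta_\gamma=\theta\circ\gamma^{-1}$ add up to $1$. For
$u\in{\rm Hom}_\Gamma(C_{j+1},Q)$ define
\[(hu)(e)=\sum_{\gamma\in\Gamma}\theta_\gamma\;u(\gamma s\gamma^{-1}e).\]
This sum is locally finite on $\Omega$ and equivariant in $e$. By Lemma
\ref{contract}, $h$ is a homotopy between the identity and zero in positive
degrees. It only remains to check that $(hu)(e)$ extends across $\Lambda$.

Extend the values of $u$ on a basis of $C_{j+1}$ over $\cc\Gamma$ to
distributions on $\pl X$, of some order $k$. An element $\gamma$ acts on $C^k$
sections with norm at most $ce^{c|\gamma|}$. By Lemma \ref{contract}, the term
of index $\gamma$ therefore satisfies
\[|\langle\theta_\gamma u(\gamma s\gamma^{-1}e),\psi\rangle|\leq
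c'e^{c'|\gamma|}\,\|\psi\|_{C^k({\rm supp}\,\theta_\gamma)}\]
for test sections $\psi$ with compact support in $\Omega$. By convex
co-compactness, the support of $\theta_\gamma$ lies within distance
$O(e^{-|\gamma|})$ of $\Lambda$. Since $\psi$ vanishes near $\Lambda$, Taylor's
formula bounds the last norm by $c_le^{-l|\gamma|}\|\psi\|_{C^{k+l}(\pl X)}$ for
every $l$. For large $l$ the sum over $\gamma$ converges. Thus $(hu)(e)$ is
continuous for the norm of $C^{k+l}(\pl X)$, and it extends by the Hahn--Banach
theorem.
\end{proof}

\begin{thebibliography}{99}
\bibitem{APS} M.~F. Atiyah, V.~K. Patodi, I.~M. Singer, \emph{Spectral asymmetry
and Riemannian geometry I}, Math. Proc. Cambridge Philos. Soc. 77 (1975), 43--69.
\bibitem{BOO} T. Branson, G. \'Olafsson, B. \O rsted, \emph{Spectrum generating
operators and intertwining operators for representations induced from a maximal
parabolic subgroup}, J. Funct. Anal. 135 (1996), 163--205.
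\bibitem{BO1} U. Bunke, M. Olbrich, \emph{Gamma-cohomology and the Selberg zeta
function}, J. Reine Angew. Math. 467 (1995), 199--219.
\bibitem{BO2} U. Bunke, M. Olbrich, \emph{Group cohomology and the singularities
of the Selberg zeta function associated to a Kleinian group}, Ann. of Math. 149
(1999), 627--689.
\bibitem{BO3} U. Bunke, M. Olbrich, \emph{The spectrum of Kleinian manifolds},
J. Funct. Anal. 172 (2000), 76--164.
\bibitem{BO4} U. Bunke, M. Olbrich, \emph{Towards the trace formula for
convex-cocompact groups}, preprint (2000).
\bibitem{DR} N.~V. Dang, G. Rivi\`ere, \emph{Topology of Pollicott--Ruelle
resonant states}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 21 (2020), 827--871.
\bibitem{DP} M. Doll, A. Pohl, \emph{The divisor of the twisted Selberg zeta
function}, arXiv:2607.14981.
\bibitem{DFG} S. Dyatlov, F. Faure, C. Guillarmou, \emph{Power spectrum of the
geodesic flow on hyperbolic manifolds}, Anal. PDE 8 (2015), 923--1000.
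\bibitem{DG} S. Dyatlov, C. Guillarmou, \emph{Pollicott--Ruelle resonances for
open systems}, Ann. Henri Poincar\'e 17 (2016), 3089--3146.
\bibitem{Fr} D. Fried, \emph{The zeta functions of Ruelle and Selberg I}, Ann.
Sci. \'Ecole Norm. Sup. 19 (1986), 491--517.
\bibitem{GMP} C. Guillarmou, S. Moroianu, J. Park, \emph{Eta invariant and
Selberg zeta function of odd type over convex co-compact hyperbolic manifolds},
Adv. Math. 225 (2010), 2464--2516; arXiv:0901.4082.
\bibitem{GLZ} L. Guillop\'e, K.~K. Lin, M. Zworski, \emph{The Selberg zeta
function for convex co-compact Schottky groups}, Comm. Math. Phys. 245 (2004),
149--176.
\bibitem{Ho} L. H\"ormander, \emph{The analysis of linear partial differential
operators I}, Springer, 1983.
\bibitem{Ja} J.~C. Jantzen, \emph{Moduln mit einem h\"ochsten Gewicht}, Lecture
Notes in Math. 750, Springer, 1979.
\bibitem{Ju} A. Juhl, \emph{Cohomological theory of dynamical zeta functions},
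Progr. Math. 194, Birkh\"auser, 2001.
\bibitem{KS} A.~W. Knapp, E.~M. Stein, \emph{Intertwining operators for
semisimple groups}, Ann. of Math. 93 (1971), 489--578.
\bibitem{Le} H. Lee, \emph{Regularized Ray--Singer analytic torsion on odd
dimensional convex-cocompact hyperbolic manifolds}, arXiv:2611.20716.
\bibitem{MT} A. McIntyre, L.~A. Takhtajan, \emph{Holomorphic factorization of
determinants of Laplacians on Riemann surfaces and a higher genus generalization
of Kronecker's first limit formula}, Geom. Funct. Anal. 16 (2006), 1291--1323.
\bibitem{Mi} J.~J. Millson, \emph{Closed geodesics and the $\eta$-invariant},
Ann. of Math. 108 (1978), 1--39.
\bibitem{MS} H. Moscovici, R.~J. Stanton, \emph{Eta invariants of Dirac
operators on locally symmetric manifolds}, Invent. Math. 95 (1989), 629--666.
\bibitem{Ol} M. Olbrich, \emph{Cohomology of convex cocompact groups and
invariant distributions on limit sets}, arXiv:math/0207301.
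\bibitem{PaP} J. Parkkonen, F. Paulin, \emph{On strictly convex subsets in
negatively curved manifolds}, J. Geom. Anal. 22 (2012), 621--632.
\bibitem{PP} S.~J. Patterson, P.~A. Perry, \emph{The divisor of Selberg's zeta
function for Kleinian groups}, with an appendix by C. Epstein, Duke Math. J. 106
(2001), 321--390.
\bibitem{Ru} D. Ruelle, \emph{Zeta-functions for expanding maps and Anosov
flows}, Invent. Math. 34 (1976), 231--242.
\bibitem{Zo} P.~G. Zograf, \emph{Liouville action on moduli spaces and
uniformization of degenerate Riemann surfaces}, Leningrad Math. J. 1 (1990),
941--965.
\end{thebibliography}

\end{document}
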